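\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Finitely generated normal subgroups in profinite completions of hyperbolic $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be the fundamental group of an orientable hyperbolic $3$-manifold $M$ of finite volume and let $G$ be its profinite completion. We prove that a non-trivial closed normal subgroup $N$ of $G$ is finitely generated precisely when it contains a virtual fibre subgroup of $\Gamma$; then $G/N$ is virtually procyclic. In particular an epimorphism $G\to\widehat{\Z}$ with finitely generated kernel comes, up to a unit, from a fibration of $M$ over the circle. The result is uniform in the number of generators, and so the rank of a finite regular cover of $M$ is bounded in terms of its profinite rank.
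\end{abstract}

\section{Introduction}

This paper determines the finitely generated normal subgroups of the profinite completion of a hyperbolic $3$-manifold group. Throughout, $M$ is a compact connected orientable $3$-manifold whose interior has a complete hyperbolic metric of finite volume, $\Gamma=\pi_1(M)$ and $G=\widehat{\Gamma}$. We regard $\Gamma$ as a subgroup of $G$. We write $d(\cdot)$ for the minimal number of generators, topological generators in the case of a profinite group.

A non-zero homomorphism $f:\Gamma\to\Z$ is called fibred if it is induced by a bundle projection $M\to S^1$. By Stallings' theorem \cite{St} this happens exactly when $\Ker(f)$ is finitely generated. A virtual fibre subgroup of $\Gamma$ is the kernel of a fibred class of a subgroup of finite index. By Hempel and Jaco \cite{HJ} every non-trivial finitely generated normal subgroup of infinite index in $\Gamma$ comes from a fibration of $M$ or of a double cover.

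A profinite completion has far more normal subgroups than the abstract group, and in general the finitely generated ones need not have a discrete origin. In \cite{KZ} Kochloukova and Zalesskii proved that a finitely generated full normal subgroup of a right angled Artin pro-$\mathcal C$ group has finite-by-abelian quotient. In the pro-$p$ case they showed that finite generation of the kernel of an epimorphism onto $\Z_p$ depends only on which vertices are sent to zero, so that irrational characters occur in abundance. Their results are the starting point of this paper. For profinite groups of non-negative deficiency, a class which includes $G$, Grunewald, Jaikin-Zapirain, Pinto and Zalesskii \cite{GJPZ} obtained cohomological restrictions on finitely generated normal subgroups.

The question whether a fibration of $G$ is discrete has been central in the study of profinite rigidity. As Bridson and Reid point out in \cite[Remark 5.2]{BR}, the difficulty is that the image of $\Gamma$ under a map $G\to\widehat{\Z}$ need not be cyclic. Jaikin-Zapirain \cite{JZ} showed that being fibred is a profinite invariant of $3$-manifold groups, and Hughes and Kielak \cite{HK} extended this to other classes of groups. Liu \cite{Liu2} proved that an isomorphism between the completions of two hyperbolic $3$-manifold groups preserves integral cohomology up to a unit of $\widehat{\Z}$. Recently Hanany \cite{Han} showed that this unit is $\pm1$, and Xu \cite{Xu} proved profinite rigidity among lattices in $\mathrm{PSL}_2(\C)$. All these results compare $\Gamma$ with a second abstract group having the same completion. We assume no second group, and show that finite generation alone forces a discrete origin.

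\medskip
{\bf Theorem A} {\it A non-trivial closed normal subgroup $N$ of $G$ is finitely generated if and only if it contains a virtual fibre subgroup of $\Gamma$. In this case $G/N$ is virtually procyclic and $N\cap\Gamma$ is finitely generated.}

\medskip
A special case is the profinite form of the fibration theorem. For $\varphi:\Gamma\to\Z$ we denote by $\widehat\varphi:G\to\widehat\Z$ its continuous extension.

\medskip
{\bf Theorem B} {\it Let $\chi:G\to\widehat{\Z}$ be a continuous epimorphism. Then $\Ker(\chi)$ is finitely generated if and only if $\chi=\mu\widehat{\varphi}$, where $\mu\in\widehat{\Z}^{\times}$ and $\varphi:\Gamma\to\Z$ is a fibred epimorphism.}

\medskip
Theorem A holds uniformly, and in this form it has content for open subgroups too.

\medskip
{\bf Theorem C} {\it For every $d$ there are finitely many virtual fibre subgroups of $\Gamma$ such that each non-trivial closed normal subgroup $N$ of $G$ with $d(N)\le d$ contains one of them. In particular, for normal subgroups $\Delta$ of finite index in $\Gamma$, the rank $d(\Delta)$ is bounded in terms of $M$ and $d(\widehat\Delta)$.}

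\medskip
Building on work with Souto \cite{BS}, Biringer \cite{Bi} proved a finiteness theorem for subgroups of bounded abstract rank, normal or not, in closed hyperbolic $3$-manifold groups. Theorem C is restricted to normal subgroups, but it only assumes a bound on the number of generators of their finite quotients. Since $d(\widehat\Delta)\le d(\Delta)$, geometric lower bounds on the rank do not apply, and suitable finite quotients have to be produced. For $(\Z/n)^2$-covers our method gives the correct order of magnitude.

\medskip
{\bf Theorem D} {\it Let $\varphi:\Gamma\to\Z^2$ be an epimorphism and $\Delta_n=\varphi^{-1}(n\Z^2)$. There is $c>0$ such that $d(\widehat{\Delta}_n)\ge cn$ for all $n$. If some fibred class factors through $\varphi$, then both $d(\widehat\Delta_n)$ and $d(\Delta_n)$ grow linearly in $n$.}

\medskip
The main case in all four theorems is that of a finite abelian quotient $\Gamma/\Delta$. For a representation $W$ of $\Gamma$, at most $d(\widehat\Delta)\dim W$ characters $\psi$ of $\Gamma/\Delta$ satisfy $H_1(\Gamma,W\otimes\psi)\ne0$. We play this linear bound against a quadratic one: $n^2$ suitably placed characters can be made zeros of the twisted Alexander polynomial of a single representation of dimension $O(n)$. To this end we isolate, in Section 3, a horseshoe of the suspension flow in a finite cover of $M$. In Section 4 this allows us to degenerate the twisted Alexander polynomial to $\det(1-xA-yB)$, with $A$ and $B$ arbitrary invertible matrices, and to prove Theorem D. Theorems A, B and C are proved in Sections 5 and 6. The idea of reading an extremal part of the Alexander polynomial of a cover from a subsystem of the dynamics is due to Hadari \cite{Had} and Liu \cite{Liu1}, and rests on the work of Fried \cite{Fr}.

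\section{Preliminaries}

\subsection{Hyperbolic $3$-manifold groups}

We identify $\Gamma$ with a lattice in $\mathrm{PSL}_2(\C)$, acting on the closed ball $\B=\Hy\cup S^2_\infty$. Representations are finite dimensional, and complex unless stated otherwise. A character is a homomorphism to the multiplicative group of the field. We shall use the following results.

\begin{theorem}[Agol \cite{Ag}, Wise \cite{Wi}; see also \cite{AFW}]\label{agol}
A finite cover of $M$ fibres over the circle, and every finitely generated subgroup of $\Gamma$ is an intersection of subgroups of finite index.
\end{theorem}

\begin{theorem}[Kahn--Markovic \cite{KM}, Cooper--Futer \cite{CF}]\label{surfaces}
Any two distinct points of $S^2_\infty$ are separated by the limit circle of a quasi-Fuchsian closed surface subgroup of $\Gamma$.
\end{theorem}

\begin{theorem}[Friedl--Vidussi \cite{FV}]\label{vanishing}
Let $\varphi:\Gamma\to\Z$ be an epimorphism which is not fibred. Then the Alexander polynomial of $\varphi$, twisted by the regular representation $W$ of some finite quotient of $\Gamma$, is zero. Hence $H_1(\Gamma,W\otimes t^{\varphi})\neq0$ for all $t\in\C^\times$, where $t^\varphi$ is the character $\gamma\mapsto t^{\varphi(\gamma)}$.
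\end{theorem}

\begin{lemma}\label{centralizer}
Every open subgroup $U$ of $G$ has trivial centralizer in $G$.
\end{lemma}

\begin{proof}
All subgroups of finite index in $\Gamma$ are conjugacy separable \cite{HWZ}. By \cite[Proposition 3.2]{Mi} it follows that $C_G(\gamma)=\overline{C_\Gamma(\gamma)}$ for $\gamma\in\Gamma$. Choose non-commuting primitive loxodromic elements $a,b\in \Gamma$, and $k\geq1$ such that $a^k,b^k$ lie in $U$ and freely generate a free group. An element $x$ centralizing $U$ lies in $\overline{\langle a\rangle}\cap\overline{\langle b\rangle}$. By Theorem \ref{agol} the closure of a finitely generated subgroup of $\Gamma$ is its profinite completion. Hence $x^k\in\overline{\langle a^k\rangle}\cap\overline{\langle b^k\rangle}=1$, and $x=1$ because $\overline{\langle a\rangle}\simeq\widehat\Z$ is torsion-free.
\end{proof}

\subsection{Pseudo-Anosov suspension flows}

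In this subsection $f:\Gamma\to\Z$ is a fibred epimorphism, with fibre $\Sigma$ and pseudo-Anosov monodromy $F$. Our reference is \cite{FLP}. If $M$ has boundary, $F$ is obtained from a pseudo-Anosov map of a punctured surface by replacing each puncture with its circle of directions. Thus each positive power of $F$ has finitely many fixed points.

A closed trajectory is a closed orbit of the suspension flow, traversed a positive number of times; it is primitive if it is traversed once. It determines a conjugacy class in $\Gamma$, denoted by the same letter. The index $\ind(\gamma)$ of a closed trajectory $\gamma$ is the fixed point index of $F^{f(\gamma)}$ at a point of $\gamma\cap\Sigma$. The same terms are used for the lifted flow in a finite cover.

Choose a compact subset $X$ of $\widetilde\Sigma\times\{0\}\subset\widetilde M=\widetilde\Sigma\times\R$ that maps onto $\Sigma$. Let $\mathcal S\subset f^{-1}(1)$ be the finite set of those $\gamma$ for which $\gamma X$ meets the image of $X$ under the time one map. We call an element of $\Gamma$ \emph{forward} if it is conjugate to a non-empty product of elements of $\mathcal S$. Every closed trajectory is forward. A \emph{positive word} in $g,h$ is a non-empty word that does not involve $g^{-1}$ or $h^{-1}$.

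\begin{lemma}\label{horseshoe}
Let $L$ be a subspace of $H_1(\Gamma,\Q)$ of codimension at least $2$. There are loxodromic elements $g_0,h_0\in\Gamma$ with $f(g_0),f(h_0)>0$, linearly independent modulo $L$, and signs $\varepsilon(g_0),\varepsilon(h_0)$ with the following property. Each positive word $w$ in $g_0,h_0$ preserves exactly one flow line of $\widetilde M$, and the corresponding closed trajectory has index $-\varepsilon(w)$, where $\varepsilon(w)$ is the product of the signs of the letters of $w$.
\end{lemma}

\begin{proof}
Take a Markov partition for $F$, with all singularities and punctures on the boundaries of the rectangles \cite[Expos\'es 9 and 10]{FLP}. Its transition graph is strongly connected and maps to $M$ by means of the flow boxes, so directed loops at a base vertex define elements of $\Gamma$.

These loops span $H_1(\Gamma,\Q)$. Otherwise they are all killed by an epimorphism $\alpha:\Gamma\to\Z$. In the double cover defined by $\alpha$ modulo $2$ the lifted flow is again a pseudo-Anosov suspension, so it has a dense orbit and the lifted transition graph is strongly connected. A directed path between the two lifts of the base vertex projects to a loop on which $\alpha$ is odd, a contradiction.

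Choose a point whose orbit avoids the boundaries of the rectangles. The closed cylinder set of a long enough piece of its itinerary lies in the interior of a rectangle. Extend this piece to a directed loop $c$ at the base vertex. The loops $cv$, with $v$ a possibly empty directed loop, still span $H_1(\Gamma,\Q)$. Let $g_0,h_0$ be two of them which are independent modulo $L$.

A positive word $w$ is a directed loop containing $c$. The periodic orbit that it codes meets the interior of a rectangle. The union of the stable sides is forward invariant and the union of the unstable sides is backward invariant, so the whole orbit lies in the interiors of the rectangles. Thus it gives a regular closed trajectory in the class of $w$. Orient the unstable direction of each rectangle, and give each edge of the graph the sign $+1$ or $-1$ according as $F$ preserves or reverses these orientations. Let $\varepsilon$ be the product of the signs along a loop. A regular fixed point has index $-1$ if its unstable direction is preserved and $+1$ otherwise, so the index is $-\varepsilon(w)$.

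Finally, $w$ acts on the set $\widetilde\Sigma$ of flow lines as a lift of a non-trivial power of $F$. The metric completion of the interior of $\widetilde\Sigma$ in the singular flat metric is uniquely geodesic, and $w$ acts affinely on it, stretching one direction and contracting the other. It cannot preserve a non-trivial geodesic segment, so it has only one fixed point. Hence $w$ preserves no other flow line and no boundary component of $\widetilde M$. In particular $w$ is loxodromic.
\end{proof}

Let $M_1\to M$ be a finite cover with fundamental group $\Gamma_1$, and let $\Sigma_1$ be the preimage of $\Sigma$, possibly disconnected. Let $\mathcal O$ be an integral domain containing $\C$, with fraction field $K$, and let $W$ be a representation of $\Gamma_1$ over $\mathcal O$. The twisted Lefschetz zeta function is
\begin{equation}\label{zeta}
Z_W(s)=\exp\Big(\sum_{\gamma}\sum_{j\ge1}\frac{\ind(\gamma^j)}{j}\,\tr W(\gamma^j)\,s^{jf(\gamma)}\Big)\in\mathcal O[[s]],
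\end{equation}
where $\gamma$ runs over the primitive closed trajectories of $M_1$. We regard $W$ as the local system with holonomy $W(\gamma)$ along $\gamma$. The Lefschetz formula with local coefficients \cite{Fr}, \cite{Ji} says that
\begin{equation}\label{lefschetz}
Z_W(s)=\prod_{i=0}^2\det\big(1-sF_*\mid H_i(\Sigma_1,W\otimes K)\big)^{(-1)^{i+1}},
\end{equation}
where $F_*$ is induced by the time one map of the flow.

\begin{lemma}\label{torsion}
Suppose that $\det(1-W(\gamma))\ne0$ for some $\gamma\in\Gamma_1\cap\Ker(f)$. Then $Z_W\in\mathcal O[s]$. If moreover a homomorphism $\mathcal O\to\C$ kills $Z_W(1)$, then $H_*(\Gamma_1,W\otimes_{\mathcal O}\C)\neq0$.
\end{lemma}

\begin{proof}
Each component of $\Sigma_1$ has fundamental group $\Gamma_1\cap\Ker(f)$, which has neither invariants nor coinvariants in $W\otimes K$. So only the factor $i=1$ occurs in \eqref{lefschetz}, and $Z_W\in K[s]\cap\mathcal O[[s]]=\mathcal O[s]$.

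Let $\mathcal F$ be the mapping cone of $1-sF_\#$ on the cellular chain complex $C_*(\Sigma_1,W)\otimes\mathcal O[s]$. It is a based free complex, whose torsion over $K(s)$ is $\pm Z_W^{\pm1}$ by \eqref{lefschetz}; see \cite{Tu}. Its specialization under $\mathcal O\to\C$, $s\mapsto1$ computes $H_*(\Gamma_1,W\otimes_{\mathcal O}\C)$. If this homology vanishes, then $\mathcal F$ becomes contractible over the local ring of $\mathcal O[s]$ at the kernel of the specialization. Its torsion is then a unit of this local ring, so $Z_W(1)$ has non-zero image in $\C$.
\end{proof}

\subsection{Generators and twisted homology}

We write $h_i$ for $\dim H_i$.

\begin{lemma}\label{bound}
Let $\Delta$ be a normal subgroup of finite index in $\Gamma$ and let $W$ be a representation of $\Gamma$. Then
$$\sum_{\sigma}\dim\sigma\cdot h_1(\Gamma,W\otimes\sigma)\le d(\widehat\Delta)\dim W,$$
where $\sigma$ runs over the irreducible representations of $\Gamma/\Delta$.
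\end{lemma}

\begin{proof}
By Shapiro's lemma the left side is $h_1(\Delta,W)=\dim H^1(\Delta,W^*)$, which is at most $\dim Z^1(\Delta,W^*)$. The representation $W^*$ is defined over a finitely generated subring of $\C$. Its reduction $V$ modulo a maximal ideal is a representation over a finite field. As $\Delta$ is finitely presented, the cocycles form the kernel of a finite matrix, whose rank cannot increase under reduction. So $\dim Z^1(\Delta,W^*)\le\dim Z^1(\Delta,V)$. A cocycle with values in the finite module $V$ extends continuously to $\widehat\Delta$, and is therefore determined by its values on $d(\widehat\Delta)$ elements.
\end{proof}

\begin{theorem}[Isaacs--Passman; see {\cite[Theorem 12.23]{Is}}]\label{IP}
A finite group whose irreducible representations have dimension at most $d$ has an abelian subgroup of index at most $(d!)^2$.
\end{theorem}

\section{Virtual retractions onto Schottky subgroups}

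We keep the fibred class $f$ and the set $\mathcal S$. Let $g_0,h_0\in\Gamma$ be non-commuting loxodromic elements with $f(g_0),f(h_0)>0$. We shall construct a retraction of a finite index subgroup of $\Gamma$ onto a free group generated by powers of $g_0$ and $h_0$, which does not increase $f$ on forward elements. The retraction records the crossings with two surfaces. The use of a combination theorem followed by separability is in the spirit of Gitik \cite{Gi} and of Baker and Cooper \cite{BC}.

Fix $o\in\Hy$. By Theorem \ref{surfaces} there is a quasi-Fuchsian closed surface subgroup $S_1$ whose limit circle $C_1$ separates the repelling and attracting points $g_0^-,g_0^+$ of $g_0$. Passing to a subgroup of index at most $2$, we assume that $S_1$ preserves both sides of $C_1$. Let $P_1$ be one of the boundary components of the $1$-neighbourhood of the convex hull of $C_1$. It is a properly embedded plane on which $S_1$ acts cocompactly, and $P_1\cup C_1$ cuts $\B$ into two closed halves $B_1^-\ni g_0^-$ and $B_1^+\ni g_0^+$. Define $S_2,C_2,P_2,B_2^{\pm}$ in the same way for $h_0$.

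Translating these data by large negative powers of $g_0$ and $h_0$ respectively, we arrange that $B_1^-$ and $B_2^-$ are disjoint and contain none of $o,g_0^+,h_0^+$. Then there is $m_0$ such that for $m\ge m_0$ and $g=g_0^m$, $h=h_0^m$ the four sets
$$B_1^-,\quad gB_1^+,\quad B_2^-,\quad hB_2^+$$
are disjoint and miss $o$. Let $\Omega$ be their complement in $\Hy$. Its \emph{walls} are
$$P_{g^{-1}}=P_1,\quad P_g=gP_1,\quad P_{h^{-1}}=P_2,\quad P_h=hP_2.$$
By ping-pong, $H=\langle g,h\rangle$ is free on $g,h$, and the discs $a(P_i\cup C_i)$, with $a\in H$ and $i=1,2$, are pairwise disjoint and miss the limit set $\Lambda_H$. The family $\PP$ of the planes $aP_i$ is locally finite, and its dual tree is the Cayley tree of $H$. For a letter $y\in\{g^{\pm1},h^{\pm1}\}$ the wall $P_y=yP_{y^{-1}}$ lies between $\Omega$ and $y\Omega$.

A \emph{forward path} is a map $c:\R\to\Hy$ which is a constant speed geodesic on each interval $[t,t+1]$, $t\in\Z$, and satisfies $c(t)=\gamma_to$ for $t\in \Z$, where $\gamma_t\in\Gamma$ and $\gamma_t^{-1}\gamma_{t+1}\in\mathcal S$. There is $\lambda>0$ such that all forward paths are $\lambda$-Lipschitz. Since $\Gamma$ is discrete, there is a function $\kappa$ such that for all forward paths, all $t\in\R$ and all $\gamma\in\Gamma$
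\begin{equation}\label{kappa}
\dist(c(t),\gamma o)\le D\quad\Longrightarrow\quad |f(\gamma)-f(\gamma_0)-t|\le\kappa(D).
\end{equation}

\begin{lemma}\label{morse}
For each $m\ge m_0$ there is $\rho=\rho(m)$ such that any segment of a forward path joining two different walls of $\Omega$ passes within distance $\rho$ of $o$.
\end{lemma}

\begin{proof}
Let $Y$ be the closed convex hull of the union of the four walls. This union is quasiconvex, so $Y$ lies in a bounded neighbourhood of it. Hence every point of $Y$ is within some fixed distance $e$ of $\Gamma o$. Subdividing geodesics of $Y$ into pieces of length at most $1$, we find $\beta>0$ such that
$$|f(\gamma)-f(\gamma')|\le \beta(\dist(y,y')+1)$$
whenever $\gamma o,\gamma'o$ are within distance $e$ of points $y,y'\in Y$ respectively.

Choose $D>0$ with $\cosh D\ge2\beta\lambda$. Suppose that $c([t,t'])$ stays at distance at least $D$ from $Y$, with equality at both ends. The nearest point projection to $Y$ contracts its length by the factor $\cosh D$. Together with \eqref{kappa} this gives
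$$t'-t\le\beta\Big(\frac{\lambda(t'-t)}{\cosh D}+1\Big)+2\kappa(D+e),$$
so $t'-t$ is bounded. Therefore a segment with endpoints in $Y$ stays within a uniform distance $D'$ of the union of the walls. If it joins two different walls, then by connectedness one of its points is within distance $D'$ of two different walls. The set of such points is bounded, since the walls have disjoint closures in $\B$.
\end{proof}

We shall use the following observation twice. Let $\gamma$ be a forward element. There is a forward path $c$ with $\gamma c(t)=c(t+f(\gamma))$. Suppose that $\gamma$ preserves a locally finite family of disjoint planes and acts on the dual tree as a translation of length $p>0$. Let $(Q_j)_{j\in\Z}$ be the consecutive planes of the axis, so that $\gamma Q_j=Q_{j+p}$. Then $c(t)$ lies on opposite sides of $Q_j$ for $t\ll0$ and for $t\gg0$, and the first times $t_j$ at which $c$ meets $Q_j$ satisfy
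\begin{equation}\label{times}
t_j<t_{j+1},\qquad t_{j+p}=t_j+f(\gamma).
\end{equation}

\begin{lemma}\label{positive}
If $m$ is a large multiple of $m_0$, then every forward element of $H$ is conjugate in $H$ to a positive word in $g,h$.
\end{lemma}

\begin{proof}
Let $H_0$ be the group corresponding to $m_0$ and put $\kappa_0=\kappa(\rho(m_0))$. Take a multiple $m$ of $m_0$ with $f(g),f(h)>2\kappa_0$. Let $w\in H$ be forward and cyclically reduced; it is also cyclically reduced in $H_0$. By \eqref{times} and Lemma \ref{morse} applied to $H_0$, a $w$-invariant forward path passes in order within distance $\rho(m_0)$ of the points $ao$, where $a$ runs along the axis of $w$ in the Cayley tree of $H_0$. By \eqref{kappa} we get $f(a')\ge f(a)-2\kappa_0$ whenever $a$ precedes $a'$. So $w$ contains neither $g^{-1}$ nor $h^{-1}$.
\end{proof}

From now on we fix $m$ as in Lemma \ref{positive}.

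\begin{lemma}\label{cover}
For each $R\ge2\dist(o,P_1)$ there is a subgroup $\Gamma_1\ge H$ of finite index in $\Gamma$ such that the family $\QQ$ of $\Gamma_1$-translates of $P_1$ and $P_2$ has the following properties.
\begin{enumerate}
\item[(a)] If $\gamma\in\Gamma_1$ and $\gamma P_j$ meets $P_i$, then $i=j$ and $\gamma\in S_i$.
\item[(b)] A pair of planes of $\QQ$ at distance at most $R$ is a $\Gamma_1$-translate of a pair of planes of $\PP$.
\item[(c)] If $1\neq s\in\Gamma_1$ stabilizes a plane of $\PP$, then $\dist(Ho,sHo)>R$.
\item[(d)] Every plane of $\QQ$ at distance at most $R/2$ from $o$ belongs to $\PP$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $H$ acts properly discontinuously on $\B\setminus\Lambda_H$. So there are compact neighbourhoods $A_i\subset\B\setminus\Lambda_H$ of $P_i\cup C_i$ such that the sets $aA_i$, with $a\in H$ and $i=1,2$, are pairwise disjoint. The set
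$$E_i=\Lambda_H\cup Ho\cup\bigcup_{(a,j)\neq(1,i)}aA_j$$
is compact and misses $C_i$. The same is true of the closure in $\B$ of the $(R+1)$-neighbourhood of $E_i\cap\Hy$, and of the closure of $\B\setminus A_i$. Now $S_i$ is residually finite and acts properly discontinuously on $\B\setminus C_i$. Hence it has a subgroup $T_i$ of finite index such that
\begin{equation}\label{pingpong}
sE_i\subset A_i\quad\hbox{and}\quad\dist(E_i\cap\Hy,sE_i\cap\Hy)>R\qquad\hbox{for }1\neq s\in T_i .
\end{equation}
Put $\Gamma_2=\langle H,T_1,T_2\rangle$. We claim that for $\gamma\in\Gamma_2$
\begin{equation}\label{close}
\dist(P_i,\gamma P_j)\le R\quad\Longrightarrow\quad\gamma\in T_iHT_j .
\end{equation}
Write $\gamma=s_0a_1s_1\cdots a_ks_k$ with $a_l\in H$, $s_l\in T_{i_l}$, $i_0=i$, $i_k=j$ and $k\ge1$ minimal. Suppose that $k\ge2$. By minimality $s_l\ne1$ for $0<l<k$, and $(a_l,i_l)\neq(1,i_{l-1})$ for $1\le l\le k$. Thus $a_lA_{i_l}\subset E_{i_{l-1}}$, and repeated use of \eqref{pingpong} gives $s_1a_2\cdots a_kP_j\subset s_1E_{i_1}$. On the other hand $a_1^{-1}P_i\subset E_{i_1}$. Hence $\dist(P_i,\gamma P_j)>R$, which proves the claim.

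Since $T_i$ acts cocompactly on $P_i$, the elements $\gamma\in\Gamma$ with $\dist(P_i,\gamma P_j)\le R$ form finitely many double cosets $T_i\gamma T_j$. By Theorem \ref{agol} there is a subgroup $\Gamma_1\ge\Gamma_2$ of finite index in $\Gamma$ which misses those of them that are not contained in $\Gamma_2$. Then \eqref{close} holds for all $\gamma\in\Gamma_1$, and this gives (b).

If $\gamma P_j$ meets $P_i$, write $\gamma=sas'$ as in \eqref{close}. Then $aP_j$ meets $P_i$, so $a=1$, $i=j$ and $\gamma\in T_i$. This proves (a), and (c) follows from \eqref{pingpong} because $Ho\subset E_i$. A plane $Q$ as in (d) is within distance $R$ of $P_1$, so $Q=sP$ with $s\in T_1$ and $P\in\PP$. If $s\ne1$ and $P\neq P_1$, then $Q\subset sE_1$ is at distance more than $R$ from $o$, which is not the case. So $Q\in\PP$.
\end{proof}

\begin{theorem}\label{retraction}
There are a subgroup $\Gamma_1\ge H$ of finite index in $\Gamma$ and a retraction $r:\Gamma_1\to H$ such that
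$$f(r(\gamma))\le f(\gamma)$$
for every forward element $\gamma$ that lies in $\Gamma_1$, with equality only if $\gamma$ is conjugate in $\Gamma_1$ to a positive word in $g,h$.
\end{theorem}

\begin{proof}
Put $\rho=\rho(m)$ and $\omega=\max\{f(g),f(h)\}$. Choose $R$ larger than each of
$$4\rho,\qquad 2\lambda(2\kappa(\rho)+\omega),\qquad2\dist(o,go),\qquad 2\dist(o,ho),\qquad 2\dist(o,P_1),$$
and let $\Gamma_1$ and $\QQ$ be given by Lemma \ref{cover}. By (a), $\QQ$ is a locally finite family of disjoint planes, and $\Gamma_1$ acts without inversions on its dual tree. Label the oriented edge that crosses $\gamma P_1$ from $\gamma B_1^-$ to $\gamma B_1^+$ by $g$, and its reverse by $g^{-1}$. Label the translates of $P_2$ by $h^{\pm1}$ in the same way. By (a) this labelling is well defined and $\Gamma_1$-invariant. Let $r(\gamma)\in H$ be the word read along the edge path from the region containing $o$ to the region containing $\gamma o$. Then $r$ is a homomorphism, and $r(g)=g$, $r(h)=h$ by (d).

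Let $\gamma\in\Gamma_1$ be forward. If $\gamma$ fixes a vertex of the tree, then $f(r(\gamma))=0<f(\gamma)$. Otherwise take $c$, $p$, $Q_j$ and $t_j$ as in \eqref{times}, and let $y_j$ be the label of $Q_j$ in the direction of the axis. Then
$$f(r(\gamma))=\sum_{j=1}^pf(y_j).$$

Call $j$ \emph{short} if $\dist(Q_j,Q_{j+1})\le R$, and \emph{long} otherwise. If $j$ is long, let $\tau_j$ be the midpoint of $[t_j,t_{j+1}]$, an interval of length at least $R/\lambda$. Suppose that $j$ is short. No plane of $\QQ$ separates $Q_j$ from $Q_{j+1}$, so by (b) there is $a_j\in\Gamma_1$ such that both are walls of $a_j\Omega$. By Lemma \ref{morse} there is $\tau_j\in[t_j,t_{j+1}]$ with $\dist(c(\tau_j),a_jo)\le\rho$. We make these choices so that $a_{j+p}=\gamma a_j$ and $\tau_{j+p}=\tau_j+f(\gamma)$.

Suppose that $j-1$ and $j$ are both short. At $Q_j$ the axis leaves the side containing $a_{j-1}\Omega$ and enters the side containing $a_j\Omega$. Comparing labels we get $Q_j=a_{j-1}P_{y_j}=a_jy_j^{-1}P_{y_j}$. So
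$$a_j=a_{j-1}s_jy_j,$$
where $s_j\in\Gamma_1$ stabilizes $P_{y_j}$. We call $Q_j$ \emph{straight} if $j-1$ and $j$ are short and $s_j=1$.

If $Q_{i+1},\ldots,Q_k$ are straight, then by \eqref{kappa}
\begin{equation}\label{run}
\sum_{j=i+1}^kf(y_j)=f(a_k)-f(a_i)\le\tau_k-\tau_i+2\kappa(\rho).
\end{equation}
If $Q_j$ is not straight, then
\begin{equation}\label{gap}
\tau_j-\tau_{j-1}\ge R/(2\lambda).
\end{equation}
Indeed, this is clear when $j-1$ or $j$ is long. Otherwise $s_j\ne1$, so $\dist(a_{j-1}o,a_jo)>R$ by (c), and $\lambda(\tau_j-\tau_{j-1})\ge R-2\rho\ge R/2$.

Let $b$ be the number of planes among $Q_1,\ldots,Q_p$ which are not straight. If $b\ge1$, they cut a period into at most $b$ runs of straight planes. Adding \eqref{run} and \eqref{gap} over a period we obtain
$$f(\gamma)=\sum_{j=1}^p(\tau_j-\tau_{j-1})\ge f(r(\gamma))+b\Big(\frac{R}{2\lambda}-2\kappa(\rho)-\omega\Big)>f(r(\gamma)).$$
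If $b=0$, then $\gamma a_0=a_p=a_0y_1\cdots y_p$. So $\gamma$ is conjugate in $\Gamma_1$ to an element of $H$. Hence $f(r(\gamma))=f(\gamma)$, and Lemma \ref{positive} completes the proof.
\end{proof}

\section{Normal subgroups with finite abelian quotients}

We continue to assume that $f:\Gamma\to\Z$ is fibred. Fix a subspace $L\subset H_1(\Gamma,\Q)$ of codimension at least $2$ and take $g_0,h_0$ from Lemma \ref{horseshoe}. They do not commute, since commuting loxodromic elements of $\Gamma$ lie in a cyclic group. Let $g,h,H,\Gamma_1$ and $r$ be as in Theorem \ref{retraction}. The classes of $g$ and $h$ are linearly independent modulo $L$.

The last step of the next proof is an elementary substitute for the classical theorem of Dixon and Dickson \cite{Di} that plane curves have linear determinantal representations.

\begin{theorem}\label{interpolation}
Let $\psi_1,\ldots,\psi_k$ be characters of $\Gamma$, and put $x_l=\psi_l(g)$, $y_l=\psi_l(h)$. Suppose that the $k\times n^2$ matrix with entries $x_l^iy_l^j$, where $1\le i,j\le n$, has rank $k$. Then $\Gamma$ has a representation $W$ of dimension $2n[\Gamma:\Gamma_1]$ such that $H_*(\Gamma,W\otimes\psi_l)\ne0$ for all $l$.
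\end{theorem}

\begin{proof}
1) Let $A,B$ be generic invertible matrices of size $2n$, let $u$ be a variable, and put $\mathcal O_+=\C[\GL_{2n}\times\GL_{2n}][u]$ and $\mathcal O=\mathcal O_+[u^{-1}]$. Define a representation $V$ of the free group $H$ by $V(g)=\varepsilon(g)A$, $V(h)=\varepsilon(h)B$. Put $\theta=f-f\circ r:\Gamma_1\to\Z$, and for a character $\psi$ of $\Gamma$ consider the representation
$$\gamma\mapsto\psi(\gamma)\,u^{\theta(\gamma)}\,V(r(\gamma))$$
of $\Gamma_1$ over $\mathcal O$. Denote its zeta function \eqref{zeta} by $Z_\psi(A,B,u,s)$.

The element $[g,h]\in\Ker(f)$ acts as $[A,B]$. We have $\det(1-[A,B])\ne0$, because $-1$ is a commutator in $\GL_{2n}(\C)$. So $Z_\psi\in\mathcal O[s]$ by Lemma \ref{torsion}. By Theorem \ref{retraction} we have $\theta\ge0$ on the closed trajectories of the cover $M_1$ corresponding to $\Gamma_1$. Thus no negative power of $u$ occurs in \eqref{zeta}, and $Z_\psi\in\mathcal O_+[s]$.

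2) We claim that
\begin{equation}\label{limit}
Z_\psi(A,B,0,s)=\det(1-A'-B'),\qquad\hbox{where } A'=s^{f(g)}\psi(g)A,\ \ B'=s^{f(h)}\psi(h)B.
\end{equation}
When $u=0$, only the closed trajectories of $M_1$ with $\theta=0$ contribute to \eqref{zeta}. By Theorem \ref{retraction} each of them is conjugate in $\Gamma_1$ to a positive word in $g,h$. Applying $r$, we see that this word is unique up to cyclic permutation. Conversely, by Lemma \ref{horseshoe} the class in $\Gamma_1$ of a positive word $w$ contains exactly one closed trajectory of $M_1$, and its index is $-\varepsilon(w)$. This bijection commutes with taking powers, so primitive trajectories correspond to cyclic words that are not proper powers. Letting $w$ run over these words, we get
$$\log Z_\psi(A,B,0,s)=-\sum_w\sum_{j\ge1}\frac{\tr\big(w(A',B')^j\big)}{j}=-\sum_{q\ge1}\frac{\tr\big((A'+B')^q\big)}{q},$$
which is \eqref{limit}.

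3) Let $e_1,\ldots,e_n$ be the standard basis of $\C^n$. Let $J$ be the nilpotent matrix with $Je_i=e_{i+1}$ for $i<n$ and $Je_n=0$, and let $E=e_1e_n^{T}$. For an $n\times n$ matrix $X$ put
$$A_0=\begin{pmatrix}J&0\\X&0\end{pmatrix},\qquad B_0=\begin{pmatrix}0&E\\0&J\end{pmatrix}.$$
Taking a Schur complement and using that $E$ has rank one, we find
$$\det(1-xA_0-yB_0)=1-xy\,e_n^T(1-yJ)^{-1}X(1-xJ)^{-1}e_1=1-\sum_{i,j=1}^nX_{n+1-j,\,i}\,x^iy^j .$$
Fix $\alpha\in\C^\times$ so small that the numbers $z_l=1-\alpha(x_l+y_l)$ are non-zero and the matrix with entries $(x_l/z_l)^i(y_l/z_l)^j$ still has rank $k$. Since $A_0$ and $B_0$ are nilpotent, $\alpha+A_0$ and $\alpha+B_0$ are invertible for every $X$. By 1) we have a holomorphic map
$$\Phi:\C^{n^2}\times\C\to\C^k,\qquad\Phi_l(X,u)=Z_{\psi_l}(\alpha+A_0,\alpha+B_0,u,1).$$
By \eqref{limit},
$$\Phi_l(X,0)=z_l^{2n}\Big(1-\sum_{i,j=1}^nX_{n+1-j,\,i}\,(x_l/z_l)^i(y_l/z_l)^j\Big).$$
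Thus $X\mapsto\Phi(X,0)$ is a surjective affine map. It has a zero, and by the implicit function theorem $\Phi$ has a zero $(X,u)$ with $u\neq0$.

Let $W_1=u^\theta\otimes(V\circ r)$ be the complex representation of $\Gamma_1$ given by this $u$ and by $A=\alpha+A_0$, $B=\alpha+B_0$. By Lemma \ref{torsion} we have $H_*(\Gamma_1,W_1\otimes\psi_l)\ne0$ for all $l$. By Shapiro's lemma the representation $W$ of $\Gamma$ induced from $W_1$ is as required.
\end{proof}

\begin{corollary}\label{growth}
Let $\Delta$ be a normal subgroup of $\Gamma$ with $\Gamma/\Delta$ finite abelian. Then for all $n\ge1$
$$\big|\{g^ih^j\Delta\mid1\le i,j\le n\}\big|\le4[\Gamma:\Gamma_1]\,d(\widehat\Delta)\,n .$$
\end{corollary}

\begin{proof}
Let $k$ be the left side. The character table of $\Gamma/\Delta$ is invertible, so the matrix $(\psi(g^ih^j))$, with rows indexed by the characters $\psi$ of $\Gamma/\Delta$, has rank $k$. Choose $k$ independent rows $\psi_1,\ldots,\psi_k$, and let $W$ be given by Theorem \ref{interpolation}.

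Since $M$ is aspherical with zero Euler characteristic, $h_1(\Gamma,W\otimes\psi_l)+h_3(\Gamma,W\otimes\psi_l)\ge1$ for each $l$. The group $H_3(\Gamma,W\otimes\psi_l)$ is zero if $M$ has boundary, and is $(W\otimes\psi_l)^\Gamma$ otherwise. As the $\psi_l$ are distinct, the numbers $h_3$ add up to at most $\dim W$. By Lemma \ref{bound} we conclude that $k\le(d(\widehat\Delta)+1)\dim W\le2d(\widehat\Delta)\dim W$.
\end{proof}

We now drop the assumption that $M$ fibres. We shall repeatedly pass to a subgroup $\Gamma_0$ of finite index in $\Gamma$. By the Schreier formula, a subgroup $\Delta$ of finite index in $\Gamma$ satisfies
\begin{equation}\label{schreier}
d(\widehat{\Delta\cap\Gamma_0})\le[\Gamma:\Gamma_0]\,d(\widehat\Delta).
\end{equation}

\begin{proof}[Proof of Theorem D]
Let $\Gamma_0$ be the fundamental group of a fibred finite cover of $M$. Apply Corollary \ref{growth} to $\Gamma_0$, with $L$ the kernel of the map $H_1(\Gamma_0,\Q)\to\Q^2$ induced by $\varphi$. Then $\varphi(g),\varphi(h)$ generate a subgroup of some finite index $e$ in $\Z^2$. So the elements $g^ih^j$ with $1\le i,j\le n$ meet at least $n^2/e$ cosets of $\Delta_n\cap\Gamma_0$. With \eqref{schreier} this gives $n^2/e\le4[\Gamma:\Gamma_1]\,d(\widehat\Delta_n)\,n$.

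Suppose that a fibred class $f$ factors through $\varphi$. Then $\Delta_n\cap\Ker(f)$ has index $n$ in $\Ker(f)$, so $d(\widehat\Delta_n)\le d(\Delta_n)\le n\,d(\Ker(f))+1$.
\end{proof}

\section{Open normal subgroups with a bounded number of generators}

\begin{lemma}\label{degrees}
Suppose that $M$ fibres, and let $\Delta$ be a normal subgroup of finite index in $\Gamma$. Then every irreducible representation $\sigma$ of $\Gamma/\Delta$ has dimension at most $d(\widehat\Delta)$.
\end{lemma}

\begin{proof}
Let $f$ be a fibred epimorphism. The fibre has negative Euler characteristic, so $H_1(\Ker(f),\sigma)\ne0$. The monodromy has an eigenvalue on this space, so by the Wang sequence $H_1(\Gamma,t^f\otimes\sigma)\neq0$ for some $t\in\C^\times$. Apply Lemma \ref{bound} with $W=t^f$.
\end{proof}

\begin{theorem}\label{open}
For every $d$ there are finitely many virtual fibre subgroups of $\Gamma$ such that each normal subgroup $\Delta$ of finite index with $d(\widehat\Delta)\le d$ contains one of them.
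\end{theorem}

\begin{proof}
By \eqref{schreier} we may replace $\Gamma$ with a subgroup $\Gamma_0$ of finite index and each $\Delta$ with $\Delta\cap\Gamma_0$, at the cost of increasing $d$. So by Theorem \ref{agol} we may assume that $M$ fibres. By Lemma \ref{degrees} and Theorem \ref{IP}, the intersection of all subgroups of index at most $(d!)^2$ in $\Gamma$ has abelian image in each $\Gamma/\Delta$. Passing to this intersection, we need only consider those $\Delta$ that contain $[\Gamma,\Gamma]$.

For $[\Gamma,\Gamma]\le\Lambda\le\Gamma$ let $\mathcal N(\Lambda)$ be the set of subgroups $\Delta\ge\Lambda$ of finite index with $d(\widehat\Delta)\le d$. We prove the assertion for $\mathcal N(\Lambda)$ by induction on the torsion-free rank $b$ of $\Gamma/\Lambda$. Note that every subgroup of finite index in $\Gamma$ contains a virtual fibre subgroup. This settles the case $b=0$.

1) Suppose that $b=1$. Then $\Lambda$ has finite index in the kernel of an epimorphism $\varphi:\Gamma\to\Z$. If $\varphi$ is fibred, then $\Lambda$ is itself a virtual fibre subgroup: it is the kernel of the restriction of $\varphi$ to the preimage of an infinite cyclic subgroup of $\Gamma/\Lambda$.

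If $\varphi$ is not fibred, take $W$ from Theorem \ref{vanishing}. Let $\Delta\in\mathcal N(\Lambda)$ and $\varphi(\Delta)=q\Z$ with $q>0$. The $q$ characters $t^\varphi$ with $t^q=1$ are trivial on $\Delta$, so $q\le d\dim W$ by Lemma \ref{bound}. Hence the index of $\Delta$ is bounded and $\mathcal N(\Lambda)$ is finite.

2) Suppose that $b\ge2$. Apply Corollary \ref{growth} with $L$ the subspace spanned by the image of $\Lambda$, and with a fixed $n>4[\Gamma:\Gamma_1]d$. It shows that each $\Delta\in\mathcal N(\Lambda)$ contains an element $g^ih^j$ with $(i,j)\ne(0,0)$ and $|i|,|j|<n$. So $\mathcal N(\Lambda)$ is the union of finitely many sets $\mathcal N(\Lambda\langle g^ih^j\rangle)$. Since $g,h$ are independent modulo $L$, each of the groups $\Gamma/\Lambda\langle g^ih^j\rangle$ has torsion-free rank $b-1$, and the induction hypothesis applies.
\end{proof}

\section{Classifying the finitely generated closed normal subgroups}

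To apply Theorem \ref{open} to a closed subgroup $N$, we approximate $N$ by open normal subgroups with a bounded number of generators. The next proposition makes this possible.

\begin{proposition}\label{virtually abelian}
If $N$ is a non-trivial finitely generated closed normal subgroup of $G$, then $G/N$ is virtually abelian.
\end{proposition}

\begin{proof}
By Lemma \ref{centralizer}, $N$ meets every open normal subgroup of $G$ non-trivially. So we may replace $G$ with an open subgroup and $N$ with its intersection with that subgroup. Thus we assume that there is a fibred epimorphism $f:\Gamma\to\Z$.

We have $1\ne[N,G]\le N\cap\Ker(\widehat f)$, again by Lemma \ref{centralizer}. Choose $1\neq x\in N\cap\Ker(\widehat f)$ and a finite quotient of $G$ in which $x$ survives. Replace $G$ with the preimage of the cyclic group generated by the image of $x$, and divide $f$ by an integer to keep it surjective. Now there is a continuous homomorphism $\nu:G\to\Z/q$ with $\nu(x)\ne0$, and still $\widehat f(x)=0$.

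Let $Q$ be a finite quotient of $G/N$. Choose a prime $\ell$ not dividing $q|Q|$, let $k$ be the algebraic closure of $\mathbb F_\ell$, and regard $\nu$ as a character with values in $k^\times$, so that $\nu(x)\neq1$. Let $\sigma$ be an irreducible representation of $Q$ over $k$. As in Lemma \ref{degrees}, $H^1(\Ker(f),\sigma\otimes\nu)\neq0$, and there is $t\in k^\times$ such that $H^1(\Gamma,\sigma\otimes\eta)\neq0$ for $\eta=\nu t^f$. As $t$ has finite order, $\eta$ extends continuously to $G$, and $H^1(G,\sigma\otimes\eta)=H^1(\Gamma,\sigma\otimes\eta)$.

The element $x\in N$ acts on $\sigma\otimes\eta$ as the scalar $\nu(x)$, so $(\sigma\otimes\eta)^N=0$. By the inflation-restriction sequence,
$$0\neq H^1(G,\sigma\otimes\eta)\hookrightarrow\big(\sigma\otimes H^1(N,\eta)\big)^G .$$
Hence the irreducible module $\sigma^*$ embeds in $H^1(N,\eta)$, and $\dim\sigma\le\dim H^1(N,\eta)\le d(N)$.

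Since $\ell$ does not divide $|Q|$, the irreducible representations of $Q$ over $k$ and over $\C$ have the same dimensions. By Theorem \ref{IP}, the intersection of the finitely many open subgroups of index at most $(d(N)!)^2$ in $G$ has abelian image in every such $Q$, and therefore in $G/N$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that $N$ is finitely generated. By Proposition \ref{virtually abelian}, $G/N$ is a finitely generated virtually abelian profinite group, so there is $e$ such that all its open subgroups are generated by $e$ elements. Hence $d(U)\le d(N)+e$ for every open normal subgroup $U\ge N$ of $G$. Since $U$ is the profinite completion of $U\cap\Gamma$, Theorem \ref{open} gives virtual fibre subgroups $K_1,\ldots,K_n$ such that each $U$ contains one of them. If $N$ contained none, we could choose for each $i$ such a subgroup $U_i$ not containing $K_i$, and $U_1\cap\dots\cap U_n$ would give a contradiction.

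Conversely, suppose that $N$ contains the kernel $K$ of a fibred class of a subgroup $\Gamma_0$ of finite index. Then $\widehat\Gamma_0/\overline K\simeq\widehat\Z$. So $N\cap\widehat\Gamma_0$ is an extension of $\overline K$ by a procyclic group, $N\cap\Gamma_0$ is an extension of $K$ by a cyclic group, and $\widehat\Gamma_0/(N\cap\widehat\Gamma_0)$ is procyclic. It follows that $N$ and $N\cap\Gamma$ are finitely generated and that $G/N$ is virtually procyclic.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $\varphi$ is fibred, then $\Ker(\mu\widehat\varphi)=\overline{\Ker(\varphi)}$ is finitely generated. Conversely, suppose that $\Ker(\chi)$ is finitely generated. It is non-trivial, so by Theorem A it contains a virtual fibre subgroup. Thus $\chi(\Gamma)$ is virtually cyclic. Being torsion-free, it is cyclic, generated by some $\mu$, and $\mu$ is a unit because $\chi(\Gamma)$ is dense in $\widehat\Z$. So $\chi=\mu\widehat\varphi$ for an epimorphism $\varphi:\Gamma\to\Z$. By Theorem A the group $\Ker(\varphi)=\Ker(\chi)\cap\Gamma$ is finitely generated, so $\varphi$ is fibred.
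\end{proof}

\begin{proof}[Proof of Theorem C]
Let $K_1,\ldots,K_n$ be given by Theorem \ref{open} for $d+1$, and let $N$ be as in the statement. By Theorem A, $G/N$ is virtually procyclic. So $d(U)\le d+1$ for all sufficiently small open normal subgroups $U\ge N$, and as in the proof of Theorem A we conclude that $N$ contains some $K_i$.

For the last assertion let $d(\widehat\Delta)\le d$. Then $\Delta$ contains some $K_i$, which is the kernel of a fibred class of a subgroup $\Gamma_i$ of finite index. Hence $d(\Delta)\le d(K_i)+1+[\Gamma:\Gamma_i]$.
\end{proof}

\begin{corollary}
The group $G$ has a non-trivial finitely generated closed normal subgroup of infinite index if and only if $\Gamma$ maps onto $\Z$ or onto the infinite dihedral group with finitely generated kernel.
\end{corollary}

\begin{proof}
Let $N$ be such a subgroup. By Theorem A, $N\cap\Gamma$ is finitely generated and $\Gamma/(N\cap\Gamma)$ is virtually cyclic. This quotient is dense in $G/N$, hence infinite, so it maps onto $\Z$ or onto the infinite dihedral group with finite kernel. For the converse take the closure of the kernel.
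\end{proof}

The next corollary was proved by Liu \cite{Liu2} in the case where $\Pi$ is itself a hyperbolic $3$-manifold group.

\begin{corollary}
Let $\Pi$ be any finitely generated group and $\Psi:G\to\widehat\Pi$ an isomorphism of profinite groups. If $\alpha:\Pi\to\Z$ is an epimorphism with finitely generated kernel, then $\widehat\alpha\circ\Psi$ is a unit multiple of a fibred class of $M$, and $\Psi^{-1}(\overline{\Ker(\alpha)})$ is the closure of the corresponding fibre subgroup.
\end{corollary}

\begin{proof}
We have $\Ker(\widehat\alpha)=\overline{\Ker(\alpha)}$, so Theorem B applies to $\widehat\alpha\circ\Psi$.
\end{proof}

{\bf Example.} Hyperbolicity cannot be dropped. The right angled Artin group $F(a,b)\times\langle z\rangle$ is the fundamental group of the product of a pair of pants with a circle. For $\xi\in\widehat\Z\setminus\Z$ define an epimorphism $\chi$ from its profinite completion onto $\widehat\Z$ by $\chi(a)=\xi$, $\chi(b)=0$ and $\chi(z)=1$. Then $\Ker(\chi)$ is generated by $az^{-\xi}$ and $b$, although the image of the abstract group under $\chi$ is not cyclic.

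\end{document}
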